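\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\bC}{{\mathbf{C}}}
\newcommand{\bF}{{\mathbf{F}}}
\newcommand{\bG}{{\mathbf{G}}}
\newcommand{\tG}{{\tilde{\mathbf{G}}}}
\newcommand{\bH}{{\mathbf{H}}}
\newcommand{\bL}{{\mathbf{L}}}
\newcommand{\bN}{{\mathbf{N}}}
\newcommand{\bO}{{\mathbf{O}}}
\newcommand{\bZ}{{\mathbf{Z}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\fA}{{\mathfrak{A}}}
\newcommand{\fS}{{\mathfrak{S}}}
\newcommand{\ad}{{\operatorname{ad}}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{L}}
\newcommand{\PSU}{\operatorname{U}}
\let\la=\lambda
\let\vhi=\varphi

\newtheorem{thm}{Theorem}[section]
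\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\begin{document}

\title{Maximal Heights and Abelian Subgroups of Defect Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if the characters in a $p$-block of a finite group have height at
most $e$, then its defect groups have an abelian subgroup of index at most
$p^{ce^2}$, for an absolute constant $c$. This settles two conjectures made by
Moret\'o in 2003: the largest height bounds the character degrees of a defect
group, and it bounds its derived length logarithmically. The proof also yields
a quantitative It\^o--Michler theorem for $p$-constrained groups, relative to a
central character.
\end{abstract}

\maketitle

\section{Introduction}
How far from abelian can a defect group be if all the characters in its block
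have small height? Let $B$ be a $p$-block of a finite group $G$ with defect
group $D$. The height $h(\chi)$ of $\chi\in\Irr(B)$ is defined by
$\chi(1)_p=|G:D|_p\,p^{h(\chi)}$, and we write $e(B)$ for the largest height
in~$B$. In particular, $p^{e(D)}$ is the largest character degree of~$D$.
Brauer's Height Zero Conjecture, now a theorem \cite{KM,MNST,Ru}, says that
$e(B)=0$ exactly when $D$ is abelian.

In 2003, A.~Moret\'o conjectured that $e(D)$ is bounded in terms of $e(B)$, and
that the derived length of $D$ is bounded by a logarithmic function of $e(B)$
(see \cite{Mo04}, and parts (1) and (2) of Conjecture~4.5 in the recent survey
\cite{Mo26}). Our main result proves the first of these conjectures, with a
bound that does not depend on the prime.

\begin{thmA}
 There is an absolute constant $c$ with the following property. If $B$ is a
 $p$-block of a finite group with defect group $D$, then $D$ has an abelian
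 subgroup of index at most $p^{c\,e(B)^2}$. In particular,
 $e(D)\le c\,e(B)^2$.
\end{thmA}

Since this bound is polynomial, the second conjecture follows.

\begin{thmB}
 There is an absolute constant $c$ such that, for every $p$-block $B$ with
 non-abelian defect group $D$, the derived length of $D$ is at most
 $2\log_2e(B)+c$.
\end{thmB}

The order of growth in Theorem~B is best possible, as the Sylow $p$-subgroups
of $\GL_n(p)$ show. We do not know whether the square in Theorem~A can be
removed, and we have not tried to compute the constants. A third conjecture of
Moret\'o, on the \emph{number} of heights, is not addressed here.
\medskip

The closest earlier result is that of Gluck and Wolf \cite{GW}, who bounded the
derived length of $D$ by $2e(B)+1$ when $G$ is $p$-solvable. Moret\'o's
conjectures have been studied for symmetric and general linear groups
\cite{Mo04,FLZ,GMS}, but as far as we know Theorems~A and~B are new even for
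solvable groups, and also for principal blocks. If one controls the $p$-parts
of \emph{all} character degrees of $G$, then $|G:\bO_p(G)|_p$ is bounded, by
\cite{MW,YQ}; a single block does not bound this index. The Eaton--Moret\'o
conjecture \cite{EM}, on which there has been recent progress
\cite{AGNS,LWZZ}, concerns the smallest positive height instead.
\medskip

For $p$-constrained groups with central $p'$-core, one block does suffice.

\begin{thmC}
 There is an absolute constant $c$ with the following property. Suppose that
 $\bF^*(G)=Z\times\bO_p(G)$, where $Z$ is a central $p'$-subgroup of $G$, and
 let $\la\in\Irr(Z)$. If $\chi(1)_p\le p^e$ for all $\chi\in\Irr(G|\la)$, then
 $|G:\bO_p(G)|_p\le p^{ce^2}$.
\end{thmC}

Our starting point is the method by which Malle and Navarro \cite{MN} obtain
their Galois version of the height zero conjecture. They produce positive
height by inducing a character of a normal subgroup that has been chosen to be
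moved. In groups of Lie type they see that it is moved from the eigenvalues of
a semisimple element. The top of the group is handled by an It\^o--Michler
theorem, because above the centraliser of a Sylow subgroup of a normal subgroup
the block imposes no condition. We make each of these steps quantitative, and
carry them out for arbitrary blocks. (The Galois automorphism of \cite{MN} is
not itself needed.) The use of characters to colour the components, and the
reduction by nilpotent blocks, are as in \cite{MNST}. We rely on the height zero
theorem and on the classification of finite simple groups.

The main new difficulty is that a non-principal block need not contain any
character of a given factor group. A large alternating composition factor might
therefore disappear when one passes to an inertia group.
Theorem~\ref{thm:affine} shows that any such loss can be traded for height.
\medskip

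Section~\ref{sec:simple} contains what we need on almost simple groups, and
Section~\ref{sec:orbits} the results on orbits. These are applied to normal
subgroups in Section~\ref{sec:normal}. The three theorems are proved in
Section~\ref{sec:A}.

\section{Blocks of almost simple groups}   \label{sec:simple}

Our notation is that of \cite{Is,Na}. We write $\nu$ for the $p$-adic
valuation, $\nu(G)=\nu(|G|)$, $\nu(G:H)=\nu(|G:H|)$, and
$d(\chi)=\nu(G)-\nu(\chi(1))$ for $\chi\in\Irr(G)$. \emph{All constants implied
by the symbol $O(\ )$ are absolute.} For a $p$-group $P$, let $p^{a(P)}$ be the
smallest index of an abelian subgroup. This does not increase on passing to
sections, and by a theorem of Isaacs and Passman \cite[Thm.~12.26]{Is},
\begin{equation}   \label{eq:IP}
  e(P)\le a(P)\le 4e(P).
\end{equation}
We use freely that a defect group meets a normal subgroup in a defect group of
a covered block \cite[Thm.~9.26]{Na}, and that a defect group of a central
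product is the product of its intersections with the factors
\cite[Cor.~2.9]{MNST}.

\subsection{Existence of characters of small defect}
Let $f^\mu$ be the degree of the character of $\fS_w$ labelled by the partition
$\mu$ of $w$.

\begin{lem}   \label{lem:part}
 {\rm(a)} Every $w\ge0$ has a partition $\mu$ with $\nu(w!)=O(\nu(f^\mu)+1)$.

 {\rm(b)} If $n$ exceeds a suitable absolute constant, then each character of
 $\bZ(2.\fA_n)$ lies under some $\chi\in\Irr(2.\fA_n)$ with
 $\nu(\chi(1))\ge\nu(n!)/4$.
\end{lem}

\begin{proof}
For $p\ge5$ there are $p$-cores of every size \cite{GO}. Among the $2$-cores
$(k,k-1,\ldots,1)$, and among the $3$-cores $(2k-1,\ldots,3,1)$ and
$(2k,\ldots,4,2)$, there is one of size $m\equiv w\pmod p$ with
$0\le w-m=O(\sqrt w)$. Any $\mu$ with this core has
$\nu(f^\mu)\ge\nu(w!)-O(\sqrt w)$. This gives (a), and (b) for the trivial
character. For spin characters we use that there are $p$-bar cores of every
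size if $p\ge11$ \cite{Ki}. If $3\le p\le7$ we argue as before with the bar
cores $(kp+1,\ldots,p+1,1)$, and if $p=2$ we take a basic spin character, of
degree $2^{\lfloor(n-2)/2\rfloor}$.
\end{proof}

\begin{lem}   \label{lem:defchar}
 Let $S$ be quasi-simple with centre of order prime to $p$, such that
 $S/\bZ(S)$ is of Lie type in characteristic~$p$, but not of type $A_1$. Then
 every $\la\in\Irr(\bZ(S))$ lies under some $\chi\in\Irr(S)$ of positive defect
 with $\nu(S)=O(\nu(\chi(1))+1)$.
\end{lem}

\begin{proof}
Discarding finitely many groups, we may take $S=\bG^F$ with $\bG$ simply
connected. Let $\la=1$. For $\PSU_3(q)$, $^2B_2(q)$ and $^2G_2(q)$ take the
unipotent characters of degrees $q(q-1)$, $(q-1)\sqrt{q/2}$ and
$(q^2-1)\sqrt{q/3}$. In the other cases there is a proper $F$-stable parabolic
subgroup whose Levi complement $\bL$ has a fixed positive proportion of the
roots. Let $\chi$ be the Alvis--Curtis dual of a non-trivial constituent of the
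corresponding permutation character. Then $\chi$ is not the Steinberg
character, and $\chi(1)_p\ge|\bL^F|_p/n_\chi$, where the denominator $n_\chi$
of the degree polynomial is at most $\max(120,2^{\operatorname{rk}\bG})$ (see
\cite[Ch.~3 and~4]{GM}). So $\chi$ is as claimed.

If $\la\ne1$, the series $\cE(\bG^F,s)$ lies over $\la$ for all semisimple $s$
in a certain coset of $[\bG^{*F},\bG^{*F}]$. Every coset meets the centre of an
$F$-stable Levi subgroup $\bL^*$ with a fixed positive proportion of the roots:
in type $A$ use the matrices $\operatorname{diag}(x,1,\ldots,1)$, and in the
other types remove one or two suitable end nodes from the Dynkin diagram. For
such $s$, a Jordan correspondent of the Steinberg character has degree
divisible by $|\bL^{*F}|_p$.
\end{proof}

The rest of this section is devoted to the following result.

\begin{thm}   \label{thm:simple}
 Let $S\le N$ be normal subgroups of $G$, where $S$ is quasi-simple and both
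 $\bZ(S)$ and $N/S\bC_N(S)$ are $p'$-groups. Let $B$ be a block of $G$ with
 defect group $D$, covering $G$-invariant blocks $b$ of $S$ and $b_N$ of $N$.
 Suppose that $D\cap S$ is non-abelian and that $D$ fixes every character in
 $\Irr(b_N)$. Then $a(D/\bC_D(S))=O(e(b))$.
\end{thm}

We write $\bar S=S/\bZ(S)$, $\bar D=D/\bC_D(S)\le\Aut(\bar S)$ and
$D_0=D\cap S$. Since $S\bC_G(S)$ is a central product, $\bar D\cap\bar S$ is
the isomorphic image of $D_0$. Also $e(b)\ge1$ by the height zero theorem. So
we may ignore additive constants, and finitely many groups $S$. This disposes
of the sporadic groups, the Tits group and the exceptional covering groups.

\subsection{Alternating groups and defining characteristic}

\begin{prop}
 Theorem~{\rm\ref{thm:simple}} holds if $\bar S$ is alternating, or of Lie type
 in characteristic~$p$.
\end{prop}

\begin{proof}
Let $\bar S=\fA_n$, and let $w$ be the weight of a block of $\fS_n$, or of a
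double cover, above $b$. If $p$ is odd then $D_0$ is isomorphic to a Sylow
$p$-subgroup of $\fS_{pw}$, so $a(D_0)\le\nu(w!)$. If $p=2$ then $S=\fA_n$ and
$|D_0|\le2^{2w}$. Take $\mu$ as in Lemma~\ref{lem:part}(a). By the hook and bar
formulae \cite{Ol93}, a character whose $p$-quotient, or $p$-bar quotient, has
the ordinary partition $\mu$ as its only non-empty entry has height
$\nu(f^\mu)$. Hence $e(b)\ge\nu(f^\mu)-1$, and we are done as
$|\bar D:D_0|\le4$.

In defining characteristic, $D_0$ is a Sylow subgroup and $\Irr(b)$ consists of
all characters of positive defect over one central character
\cite[Thm.~6.18]{CE04}. As $D_0$ is non-abelian, $S$ is not of type $A_1$. Since
$\nu(\Aut(\bar S))=O(\nu(S))$, Lemma~\ref{lem:defchar} gives
$\nu(\bar D)=O(e(b))$.
\end{proof}

\subsection{Groups of Lie type of small rank}
From now on $S$ is a central quotient of $\bG^F$, where $\bG$ is simple and
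simply connected in characteristic $r\ne p$. Let $J$ be the group of
inner-diagonal automorphisms of $\bar S$, and let $\vhi$ be the automorphism
induced by $x\mapsto x^r$, of order $f$ say. Then $J\langle\vhi\rangle$ has
index at most~$6$ in $\Aut(\bar S)$, and $\vhi$ is central modulo $J$
\cite[Thm.~2.5.12]{GLS}. Choose $y\in\bar D\cap J\vhi^m$, with $f=mp^j$, which
generates $\bar D\cap J\langle\vhi\rangle$ modulo $\bar D\cap J$. With
$a_0=\nu(r^{2(p-1)}-1)$ we have
\begin{equation}   \label{eq:lte}
  \nu(r^{2(p-1)t}-1)=a_0+\nu(t)\qquad\text{for all }t\ge1.
\end{equation}
For $u\in D_0$, let $\Sigma(u)$ be the set of eigenvalues of $u$ on the Lie
algebra of $\bG_\ad$. The next lemma is our form of the eigenvalue argument in
\cite[\S2]{MN}.

\begin{lem}   \label{lem:eigen}
 If $u\in D_0$ has order $p^k$, then $k\le a_0+\nu(m)+\log_p|\Sigma(u)|$.
\end{lem}

\begin{proof}
Some character of $b_N$ does not vanish at $u$, since $u$ lies in a defect
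group. All of them take the same value at $u$ and $u^y$. By block orthogonality
\cite[Cor.~5.11]{Na}, these elements are $N$-conjugate. So $y$ acts on the
$N$-orbit of the class $u^S$. This orbit has length prime to $p$, whence some
$N$-conjugate of $y$ fixes $u^S$. That conjugate lies in $J\vhi^m$, so
$\Sigma(u)$ is stable under $\zeta\mapsto\zeta^{r^m}$. Some $\zeta\in\Sigma(u)$
has order $p^k$. Thus $p^k$ divides $r^{mt}-1$ for some $t\le|\Sigma(u)|$, and
we apply \eqref{eq:lte}.
\end{proof}

\begin{prop}
 Theorem~{\rm\ref{thm:simple}} holds if $\bG$ has rank at most~$8$.
\end{prop}

\begin{proof}
The group $D_0$ normalises a maximal torus \cite[II.5.16]{SS}, so it has an
abelian subgroup of bounded index. By the Chermak--Delgado theorem
\cite[Thm.~1.41]{Is08} it has a characteristic one, $T$ say. The set $X$ of
linear characters of $T$ occurring in the Lie algebra generates $\Irr(T)$, and
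$|X|\le248$. Composition with $y$ maps $X$ onto $\{\xi^{r^m}\mid\xi\in X\}$. So
for $t=248!$, the element $y^t$ acts on $T$ as $u\mapsto u^{r^{mt}}$. By
Lemma~\ref{lem:eigen}, the exponent of $T$ is at most $p^{a_0+\nu(m)+8}$. Since
$y$ is a $p$-element, \eqref{eq:lte} shows that $y_1=y^{p^{8+\nu(t)}}$
centralises $T$. Then $T\langle y_1\rangle$ is abelian, and
$\nu(\bar D:T\langle y_1\rangle)=O(1)$ because $|J:\bar S|\le9$.
\end{proof}

\subsection{Classical groups}   \label{ssec:class}
Let $\bG^F$ be of classical type over $\FF_q$. In type $A$ let $\tG=\GL_n$, so
that $\tG^F=\GL_n(\epsilon q)$ with $\epsilon=\pm1$. In the other types, let
$\bG\le\tG$ be a regular embedding if $p$ is odd, and let $\tG=\bG$ if $p=2$.
Let $\hat b$ be the block of $\bG^F$ dominating $b$, and $\tilde b$ any block of
$\tG^F$ covering $\hat b$. It lies in $\cE_p(\tG^F,s)$ for a semisimple
$p'$-element~$s$. The centraliser of $s$ is connected; let $\bH$ be dual to it.
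We need the following facts.
\begin{enumerate}
 \item[(i)] There is a unipotent block $\beta$ of $\bH^F$, with defect groups
  isomorphic to those of $\tilde b$, and a height preserving bijection
  $\Irr(\beta)\to\Irr(\tilde b)$.
 \item[(ii)] In type $A$, and also if $p=2$, the group $\bH$ is a Levi subgroup
  of $\tG$, the defect groups of $\beta$ are defect groups of $\tilde b$, and
  the map in (i) is the restriction of the bijection
  $\cE_p(\bH^F,1)\to\cE_p(\tG^F,s)$, $\psi\mapsto\pm R_\bH^{\tG}(\hat s\psi)$.
  If $p=2$, then $\beta$ is the principal block.
\end{enumerate}
See \cite{BDR} and \cite[Thm.~21.14]{CE04} for the cases in (ii), and
\cite[Thm.~1.4]{En} for the others.

\begin{lem}   \label{lem:class}
 A defect group $\tilde D$ of $\tilde b$ satisfies $a(\tilde D)=O(e(b))$.
\end{lem}

\begin{proof}
Write $\bH_\ad^F=H_1\times\cdots\times H_k$ with adjoint classical groups
$H_i$, and let $\beta_i$ be the unipotent block of $H_i$ determined by $\beta$.
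We claim that
\begin{equation}   \label{eq:sum}
  \sum_ih(\chi_i)\le e(b)+2\quad\text{if $\chi_i\in\Irr(\beta_i)$ for all $i$
  and some $\chi_i$ is unipotent.}
\end{equation}
The index of $\bH^F/\bZ(\bH)^F$ in $\bH_\ad^F$ divides
$|\bZ(\bH):\bZ^\circ(\bH)|$. This number is $1$ in type~$A$. Otherwise it is a
power of~$2$, and at most $4$ if $\bH$ is a Levi subgroup. So a constituent of
$\chi_1\times\cdots\times\chi_k$ gives a character of $\beta$, trivial on
$\bZ(\bH)^F$, of height at least $\sum h(\chi_i)-2$. Let
$\chi\in\Irr(\tilde b)$ be its image. Suppose that $\bG$ is not of type $A$. If
$p$ is odd, then $e(\tilde b)=e(b)$, because $\bZ(\bG^F)$ and
$\tG^F/\bG^F\bZ(\tG^F)$ are $2$-groups. If $p=2$, then $\chi$ is trivial on
$\bZ(\bG^F)$ and so belongs to $b$. In type $A$, $\chi$ is trivial on
$\bZ(\tG^F)_p$. A non-trivial linear character of $\tG^F$ of $p$-power order is
non-trivial on each general linear or unitary factor of $\bH^F$. As some
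$\chi_i$ is unipotent, (ii) shows that multiplication by it does not fix
$\chi$. Hence the number of constituents of $\chi$ on $\bG^F$ is prime to $p$,
and one of them is a character of $b$ of height at least $h(\chi)$. This
proves \eqref{eq:sum}.

Let $p$ be odd. We use the description of unipotent blocks in
\cite{FS82,FS89,CE94}. If $w_i$ is the weight of $\beta_i$ and $n_i=\nu(w_i!)$,
then $a(\tilde D)\le\sum n_i$. The unipotent characters of $\beta_i$ are
labelled by the partitions or symbols with a given core. Consider those whose
quotient has a single non-empty entry, a partition $\mu$ of $w_i$. By the hook
formula \cite{Ol86}, replacing $(w_i)$ by $\mu$ raises the valuation of the
degree by $\nu(f^\mu)$. So by Lemma~\ref{lem:part}(a) there is a unipotent
$\chi_i\in\Irr(\beta_i)$ with $n_i=O(h(\chi_i)+1)$. If $n_i>0$, the defect
groups of $\beta_i$ involve the quotient of $C_p\wr C_p$ by its centre, so they
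are non-abelian.

Let $p=2$, and let $n_i$ be the valuation of the order of the absolute Weyl
group of $H_i$. As $\tilde D$ normalises an $F$-stable maximal torus of $\bH$,
again $a(\tilde D)\le\sum n_i$. Each $H_i$ has non-abelian Sylow $2$-subgroups.
Suppose that $H_i$ is defined over $\FF_{q_i}$ with $q_i\equiv1\pmod4$. The
degree polynomial of the principal series unipotent character labelled by a
character $\phi$ of the relative Weyl group has value $\phi(1)$ at~$1$. The
values at $q_i$ and at $1$ of any cyclotomic polynomial other than $X-1$ have
the same $2$-part, so this character has height $\nu(\phi(1))$. The relative
Weyl group maps onto some $\fS_w$ with $n_i=O(w)$. So again
$n_i=O(h(\chi_i)+1)$ for a unipotent $\chi_i$. The case $q_i\equiv3\pmod4$
follows by Ennola duality for unipotent degrees.

In both cases, if $n_i>0$ then $\beta_i$ has a character of positive height, by
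the height zero theorem. By \eqref{eq:sum} there are at most $e(b)+3$ such $i$.
Applying \eqref{eq:sum} to the unipotent characters found above, we get
$\sum n_i=O(e(b))$.
\end{proof}

\begin{prop}
 Theorem~{\rm\ref{thm:simple}} holds if $\bG$ has rank larger than~$8$.
\end{prop}

\begin{proof}
We first show that $a(\bar D\cap J)=O(e(b))$. Outside type $A$ this follows
from Lemma~\ref{lem:class}, as $|J:\bar S|\le4$ and $D_0$ is a section of
$\tilde D$. In type $A$, let $D_1\le D$ be the preimage of $\bar D\cap J$. The
block of $SD_1$ covering $b$ has defect group $D_1$ \cite[Problem~9.4]{Na}, so
the block of $Y=SD_1/\bC_D(S)$ covering $b$ has defect group $\bar D\cap J$
\cite[Thm.~9.9]{Na}. Since $\bZ(S)$ is a $p'$-group, the extension $Y$ of $S$
is determined up to isomorphism by the $p$-subgroup $Y/S$ of $\Out(S)$. Hence
$Y$ is a central quotient of a group between $\bG^F$ and $\tG^F$. It follows
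that $\bar D\cap J$ is a section of $\tilde D$ for a suitable $\tilde b$, and
Lemma~\ref{lem:class} applies again.

It remains to show that $j=O(1)$. By Lemma~\ref{lem:eigen} it is enough to find,
in some conjugate of $D_0$, an element $u$ of order at least
$p^{a_0+\nu(f)-O(1)}$ with $|\Sigma(u)|\le p^{O(1)}$. Note that $r^f$ is $q$ or
$q^2$.

Let $p$ be odd, $a=a_0+\nu(f)=\nu(q^{p-1}-1)$, and let $\zeta$ be a root of
unity of order $p^a$. The subgroup $\Lambda=\langle-1,q\rangle$ of
$(\ZZ/p^a\ZZ)^\times$ has order dividing $p-1$. We construct $u$ of order
$p^a$ whose eigenvalues on the natural module are among $1$ and the $\zeta^l$,
$l\in\Lambda$; then $|\Sigma(u)|\le p^2$. In type $A$, some $w_i$ is at least
$p$, because $D_0$ is non-abelian. So $\tilde D$ contains the Sylow
$p$-subgroup of a torus $\GL_1((\epsilon q)^t)^2$ of order divisible by~$p$,
and we take $u=(\zeta,\zeta^{-1})$ in this torus. It has determinant~$1$. In
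the other types, let $z\in D_0$ have order $p$, and choose $\zeta$ such that
$\omega=\zeta^{p^{a-1}}$ is an eigenvalue of $z$ on the natural module. Let $u$
act as $\zeta^l$ on the $\omega^l$-eigenspace of $z$ for $l\in\Lambda$, and
trivially on the other eigenspaces. This is an $F$-stable isometry, and it
defines a central $p$-element of $\bC_S(z)$. So $u$ lies in the defect groups
of all blocks of $\bC_S(z)$. One of these blocks induces $b$, whence $u$ is
conjugate into $D_0$.

Let $p=2$. We may assume that $4$ divides $f$, so $q\equiv1\pmod8$. Let
$\zeta\in\FF_q^\times$ have order $(q-1)_2\ge2^{a_0+\nu(f)-2}$. By (ii), $\bH$
is not a torus. Choose an $F$-stable Borel subgroup of $\bH$ and an $F$-stable
maximal torus in it, and let $\gamma$ be the sum of an $F$-orbit of simple
coroots. Then $u=\gamma(\zeta)\in[\bH,\bH]^F$ lies in a defect group of
$\hat b$. The simple roots of $\bH$ extend to a base for $\bG$, and a root in a
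classical system is orthogonal to all but at most six members of a base. So the
integers $\langle\alpha,\gamma\rangle$, for $\alpha$ a root of $\bG$, are
bounded, and one of them is $1$ or~$2$. Thus the image of $u$ in $S$ is as
required.
\end{proof}

All simple groups have now been considered, and Theorem~\ref{thm:simple} is
proved.

\section{Orbits}   \label{sec:orbits}

\subsection{Affine actions}
Let $n_0$ be a sufficiently large absolute constant. For a finite group $G$,
let $\Psi(G)$ be the sum of the numbers $\nu(n!/n_0!)$ over the composition
factors $\fA_n$ of $G$ with $n>n_0$, and put
$$\delta(G)=\nu(G)-\Psi(G)/4.$$
Both functions are additive on extensions. Note that $\nu(n!)\le2\Psi(\fA_n)$
if $n\ge2n_0$. We call an action of $G$ on a non-empty finite set $\Omega$
\emph{affine} if $G$ normalises a transitive abelian group of permutations
of~$\Omega$.

\begin{thm}   \label{thm:affine}
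 Let $\pi$ be a homomorphism defined on $G$, and let $G$ act on $\Omega$.
 Suppose that one of the following holds.
 \begin{enumerate}
  \item[\rm(a)] The action is affine.
  \item[\rm(b)] The group $G$ acts on a finite set
   $\Gamma=\Gamma_1\sqcup\cdots\sqcup\Gamma_t$, permuting the non-empty sets
   $\Gamma_i$, the stabiliser of each $\Gamma_i$ induces a solvable group on it,
   and $\Omega=\prod\Gamma_i$ is the set of transversals.
 \end{enumerate}
 Then $\delta(\pi(G_\omega))\le\delta(\pi(G))$ for some $\omega\in\Omega$.
\end{thm}

\begin{proof}
First we deduce (b) for $G$ from (a) for the subgroups of $G$, by induction on
$|\Gamma|$. Treating the orbits on $\{\Gamma_1,\ldots,\Gamma_t\}$ one after the
other, we may assume that there is only one. Replacing $\Gamma$ by an orbit, we
may assume that $G$ is transitive on $\Gamma$. If the group induced on
$\Gamma_1$ is imprimitive, we first choose a transversal of blocks of
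imprimitivity, and then points in these blocks. Otherwise the group induced on
$\Gamma_i$ has an abelian regular socle, and the action on $\Omega$ is affine.

We prove (a) by induction on $|G|$, and then on $|\Omega|$. Let $W$ be the
regular abelian group. Since $\delta$ is additive, we may assume that $G\ne1$
is faithful on $\Omega$. If $W$ has a proper non-zero submodule $W_0$, we first
choose a $W_0$-orbit and then a point in it. So let $W$ be irreducible, of
characteristic $\ell$. If $G\cap W\ne1$, then $G=WG_\omega$ for any $\omega$.
In this case $\pi(G_\omega)$ and $\pi(G)$ have the same non-abelian composition
factors, and we are done. Hence $G$ is faithful on $W$.

Let $N$ be a minimal normal subgroup of $G$. As $\bC_W(N)=0$, a point fixed by
$N$ is unique, and so fixed by $G$. We may thus assume that there is none. Then
$H^1(N,W)\ne0$, so $N=S_1\times\cdots\times S_l$ with the $S_i$ non-abelian
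simple. The next paragraph is a familiar argument (compare \cite{AG}).

By the K\"unneth formula, an irreducible module for a direct product of two
groups, on which both act non-trivially, has trivial first cohomology. Hence
$W=\bigoplus W_i$, where $W_i=[W,S_i]$ is centralised by $S_j$ for $j\ne i$.
Correspondingly $\Omega=\prod\Omega_i$, where $S_i$ has no fixed point on
$\Omega_i$ and the other $S_j$ act trivially on it. The module $W_1$ is
irreducible for $\bN_G(S_1)$. The same remark, applied to
$S_1\times\bC_G(S_1)$, shows that $\bC_G(S_1)$ centralises $W_1$. So it acts on
$\Omega_1$ by translations commuting with $S_1$, that is, trivially. In
particular $\bC_G(N)=1$. Thus either $\pi$ is injective or $\pi(N)=1$.

Suppose that $G\ne S_1$. By induction there is $\omega_1\in\Omega_1$ with
$\delta((S_1)_{\omega_1})\le\delta(S_1)$. Let $\Gamma_i$ be the set of
$G$-conjugates of the orbit $\omega_1^{S_1}$ that lie in $\Omega_i$. Since
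$\Out(S_1)$ is solvable, we can apply (b) to $G/N$ and the map
$G/N\to\pi(G)/\pi(N)$. The resulting transversal $\tau$ is an $N$-orbit on
$\Omega$. For $\omega\in\tau$ we have $G_\omega N/N=(G/N)_\tau$ and
$N_\omega\cong((S_1)_{\omega_1})^l$, so $\omega$ is as required.

Finally let $G$ be simple and $\pi$ injective. Any point will do unless
$G=\fA_n$ with $n>n_0$. Suppose that $W$ is the fully deleted permutation
module. By Shapiro's lemma, $H^1(\fA_n,W)=0$ if $\ell\nmid n$, and
$H^1(\fA_{n-1},W)=0$ if $\ell\mid n$. So $\fA_{n-1}$ is a point stabiliser, and
$\delta(\fA_{n-1})\le\delta(\fA_n)$. In all other cases
$\dim W\ge n(n-5)/4$ by \cite[Thm.~7]{Ja}. If $1\ne x\in G$, then every element
of $G$ is a product of $O(\log|G|/\log|x^G|)$ conjugates of $x$
\cite[Thm.~1.1]{LS01}, so $G$ is generated by twice that many. Therefore
$\bC_W(x)$ has codimension at least $\kappa\log_2|x^G|$, where $\kappa$ is a
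fixed positive multiple of $n/\log n$. The proportion of points of $\Omega$
with non-trivial stabiliser is thus at most $\sum|x^G|^{1-\kappa}$, summed over
the non-trivial classes. There are $2^{O(\sqrt n)}$ of these, each of size at
least~$n$. So the sum is less than $1$ for $n>n_0$, and there is a regular
orbit.
\end{proof}

\begin{cor}   \label{cor:defect}
 Let $N\unlhd G$ and $\theta\in\Irr(N)$. Then there is $\chi\in\Irr(G|\theta)$
 with $d(\chi)\le d(\theta)+\delta(G_\theta/N)$.
\end{cor}

\begin{proof}
We use induction on $|G:N|$. By the Clifford correspondence and
\cite[Thm.~11.28]{Is}, we may assume that $N<G$ is central. Let $M/N$ be a
minimal normal subgroup of $G/N$. It suffices to find $\eta\in\Irr(M|\theta)$
with
$$d(\eta)\le d(\theta)+\delta(M/N)\quad\text{and}\quad
  \delta(G_\eta/M)\le\delta(G/M).$$
If $M/N$ is abelian, the first condition always holds. As $\Irr(M/N)$ acts
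transitively on $\Irr(M|\theta)$, Theorem~\ref{thm:affine}(a) gives the second.
Otherwise $M$ is a central product of groups $U_i$ with $U_i/N$ simple. Let
$\Gamma_i$ consist of the $\mu\in\Irr(U_i|\theta)$ with
$\nu(\mu(1))\ge\Psi(U_i)/4$. This set is non-empty by Lemma~\ref{lem:part}(b),
and we apply Theorem~\ref{thm:affine}(b).
\end{proof}

\subsection{Permutation groups and linear groups}

\begin{lem}   \label{lem:perm}
 There is an absolute constant $m_0$ with the following property. Let $X$ be a
 permutation group on a finite set $\Omega$ such that $\nu(X:X_\Delta)\le e$
 for all $\Delta\subseteq\Omega$. Then $X$ has a subnormal subgroup $X_*$ whose
 orbits have length at most $m_0$, with $\nu(X:X_*)=O(e+\Psi(X))$.
\end{lem}

\begin{proof}
By \cite{Ca} there is $n_1\ge2n_0$ such that, in a primitive group of degree
$n>n_1$ not containing $\fA_n$, at least half of all subsets have trivial
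stabiliser. Put $m_0=n_1^2$ and $X_0=X$. As long as $X_i$ has an orbit longer
than $m_0$, partition it into blocks $\Sigma_1,\ldots,\Sigma_n$, $n>1$, that
are permuted primitively, and let $X_{i+1}$ be the kernel of this action. Let
$X_*$ be the last term. The steps with $n>n_1$ and $X_i/X_{i+1}\ge\fA_n$
contribute at most $2\Psi(X)$ to $\nu(X:X_*)$.

Consider any other step, and choose $\Delta$ uniformly at random. The numbers
$|\Delta\cap\Sigma_k|$ are independent. If $n>n_1$, their parities define a
uniformly random set of blocks. If $n\le n_1$, then $|\Sigma_k|>n_1$, and
$|\Delta\cap\Sigma_k|$ takes each value modulo $n_1$ with probability at least
$2^{-n_1}$. So these numbers are distinct with probability at least $2^{-m_0}$.
In both cases $(X_i)_\Delta\le X_{i+1}$ with probability at least $2^{-m_0}$.
Since
$$e\ge\nu(X:X_\Delta)\ge\sum_i\nu\bigl(X_i:(X_i)_\Delta X_{i+1}\bigr),$$
taking expectations shows that these steps contribute at most $2^{m_0}e$.
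\end{proof}

From now on, all vector spaces are finite and of characteristic~$p$.

\begin{lem}   \label{lem:prim}
 Let $Y=\bO^{p'}(Y)\le\GL(U)$. Suppose that $U$ is a homogeneous module for
 every characteristic subgroup of $Y$, and that the abelian ones are central.
 Suppose also that no component of $Y$ is, modulo its centre, alternating of
 degree at least $p$ or of Lie type in characteristic~$p$. Then either
 $\nu(Y)=O(1)$, or $\bC_Y(u)$ is a $p'$-group for some $u\in U$.
\end{lem}

\begin{proof}
The cyclic $p'$-group $Z=\bZ(Y)$ generates a field; let $d$ be the dimension of
$U$ over it. The $p'$-group $\bF(Y)$ has class at most~$2$ and centre $Z$, so
$|\bF(Y):Z|\le d^2$. By homogeneity, $Y$ has at most $\log_2d$ components. A
component of Lie type has order $2^{O(\log^22d)}$ by \cite{LS74}. If a
component is alternating of degree $n<p$, it has at least $p$ conjugates, since
otherwise $Y$ would induce a $p'$-group on their product. So $n<\log_2d$. An
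automorphism of $\bF^*(Y)$ that is trivial on $Z$ and on $\bF^*(Y)/Z$ is given
by a homomorphism $\bF^*(Y)/Z\to Z$. It follows that $l=\log_2|Y:Z|$ is bounded
by a fixed polynomial in $\log_22d$. Hence $l=O(1)$ or $d>l^2$.

Assume the latter, and let $x\in Y$ have order $p$. Its normal closure is
generated by at most $l$ conjugates of $x$, and fixes no non-zero vector as $U$
is homogeneous. So $\bC_U(x)$ has codimension at least $d/l>l$. There are at
most $2^l$ such elements $x$, so their fixed spaces do not cover $U$.
\end{proof}

We need some notation. Let $X$ be a group with $p$-solvable radical $R$, such
that $X/R=T_1\times\cdots\times T_k$ with simple groups $T_i$. Let $L_i$ be the
smallest normal subgroup of the preimage of $T_i$ with $p$-solvable quotient.
Then $L_i\unlhd X$ maps onto $T_i$ and has no non-trivial $p$-solvable
quotient. It therefore lies in every subnormal subgroup of $X$ whose image
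contains $T_i$. We call $L_1,\ldots,L_k$ the \emph{pieces} of $X$. Their
non-trivial images in a quotient of $X$ are the pieces of that quotient, with
the same groups $T_i$.

\begin{prop}   \label{prop:irred}
 Let $H\le\GL(V)$ be irreducible and the product of its pieces $L_i$. Let
 $e\ge1$, and suppose that $\Psi(H)\le4e$ and $\nu(H:\bC_H(v))\le e$ for all
 $v\in V$. Then $\sum\nu(T_i)=O(e)$, where the sum omits at most one index $i$,
 for which $L_i$ is quasi-simple.
\end{prop}

\begin{proof}
Write $V$ as the direct sum of the conjugates of a subspace $U$ whose
stabiliser induces a primitive group $H_1$ on it. Every set of summands is the
support of a vector, so Lemma~\ref{lem:perm} applies to the action on the
summands. Let $H_*\le H$ be the preimage of the resulting subgroup. The
$L_i\not\le H_*$ contribute $O(e)$ to the sum. If $L_i\le H_*$ moves some
summand then, being normal in $H$, it moves $U$. So the product of the
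corresponding $T_i$ is involved in $\fS_{m_0}$, and these contribute $O(1)$.

Each remaining $L_i$ fixes all summands, and induces a non-trivial normal
subgroup $\bar L_i$ of $H_1$. Let $Y$ be the product of those $\bar L_i$ that
are not quasi-simple. Its components are $p'$-groups. It is perfect, so it
centralises the abelian normal subgroups of $H_1$, which are cyclic. Orbit
lengths of a normal subgroup of $H$ divide those of $H$, so
Lemma~\ref{lem:prim} gives $\nu(Y)=O(e)$.

Let $\bar L_1,\ldots,\bar L_t$ be the quasi-simple ones. Then
$L_1,\ldots,L_t$ are quasi-simple as well, since their $p$-solvable radicals
act centrally on each summand. Over its endomorphism field, an irreducible
$L_1\cdots L_t$-submodule of $U$ is a tensor product
$W_1\otimes\cdots\otimes W_t$ of non-trivial modules, where we may assume that
$\dim W_1\ge\dim W_2\ge\cdots$. Let $I$ be the set of even indices, or the set
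of odd indices larger than~$1$. Then the multiplicity of
$W_I=\bigotimes_{i\in I}W_i$ in this module is at least $\dim W_I$. So
$\prod_{i\in I}\bar L_i$ has a regular orbit, whence
$\sum_{i\in I}\nu(T_i)\le e$.
\end{proof}

\section{Heights and normal subgroups}   \label{sec:normal}

Our first lemma combines known results. Part (a) goes back to Murai \cite{Mu}.
For (b) we use the projective form of the height zero theorem \cite{Sa}: if $Z$
is central, $\la\in\Irr(Z)$, and $\Irr(B|\la)$ is non-empty and consists of
height zero characters, then $DZ/Z$ is abelian.

\begin{lem}   \label{lem:cliff}
 Let $B$ be a block of $G$ with defect group $D$, let $N\unlhd G$, and let
 $\theta\in\Irr(N)$ lie in a block covered by $B$.
 \begin{enumerate}
  \item[\rm(a)] If $\chi\in\Irr(B|\theta)$, then
   $h(\chi)\ge h(\theta)+\nu(D^g:D^g\cap G_\theta)$ for some $g\in G$.
  \item[\rm(b)] If $h(\chi)=h(\theta)$ for all $\chi\in\Irr(B|\theta)$, then
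   $DN/N$ is abelian.
 \end{enumerate}
\end{lem}

\begin{proof}
The set $\Irr(B|\theta)$ is non-empty \cite[Thm.~9.4]{Na}. Write a member as
$\chi=\psi^G$ with $\psi\in\Irr(G_\theta|\theta)$. The block $B'$ of $\psi$
induces $B$, so its defect groups are conjugate into $D$, and
$\Irr(B'|\theta)$ induces into $\Irr(B)$ \cite[Lemma~4.13, Cor.~6.2]{Na}. Let
$(X,Z,\la)$ be the standard character triple with $Z$ central that is
isomorphic to $(G_\theta,N,\theta)$. Let $\psi^*$ correspond to $\psi$, let
$B^*$ be its block, and let $R/N$ be the image of a defect group of $B^*$. By
the theory of $\theta$-blocks \cite{Ri}, all of $\Irr(B^*|\la)$ corresponds to
characters of $B'$, and $R\le D'N$ for a defect group $D'$ of $B'$. So
$R\le(D^g\cap G_\theta)N$ for some $g$, and comparing degrees gives
$$h(\chi)=h(\theta)+\nu(D^gN:R)+h(\psi^*).$$
This proves (a). In (b) we obtain that $R=D^gN$ and that all characters in
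$\Irr(B^*|\la)$ have height zero. So $R/N$ is abelian.
\end{proof}

Thus a covered block $b$ satisfies $e(b)\le e(B)$, with strict inequality if
$DN/N$ is non-abelian. By iteration we get the following.

\begin{cor}   \label{cor:chain}
 Let $B$ be a block of $G$ with defect group $D$, and let
 $G=Y_0\unrhd Y_1\unrhd\cdots\unrhd Y_k$. Then $D\cap Y_k$ is a defect group of
 a block $b$ of $Y_k$ with $e(b)\le e(B)$, and at most $e(B)$ of the groups
 $(D\cap Y_{i-1})/(D\cap Y_i)$ are non-abelian.
\end{cor}

\begin{lem}   \label{lem:Q}
 Let $B$ be a block of $G$ with defect group $D$, and let $Q$ be a normal
 $p$-subgroup with $G=D\bC_G(Q)$. Then $e(D)\le e(B)+a(D/Q)$.
\end{lem}

\begin{proof}
Let $\theta\in\Irr(Q)$, and let $n$ be the smallest degree in $\Irr(D|\theta)$.
Take $\chi\in\Irr(B|\theta)$ and a Sylow $p$-subgroup $P$ of $G$. We begin with
a standard argument. A lattice affording $\chi$ is relatively $D$-projective.
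By the Mackey formula and Green's indecomposability theorem, $\chi_P$ is a sum
of characters induced from subgroups $D^g\cap P$. The inducing characters lie
over $G$-conjugates of $\theta$, and these are $D^g$-conjugates. So
$|P:D|\,n$ divides $\chi(1)$, whence $n\le p^{e(B)}$.

If $A/Q$ is an abelian subgroup of $D/Q$, then all members of $\Irr(A|\theta)$
have the same degree, which is at most $n$. Hence the degrees in
$\Irr(D|\theta)$ are at most $|D:A|\,n$.
\end{proof}

The next two results bound the action of a group on a normal $p$-subgroup.

\begin{prop}   \label{prop:psolv}
 Let $B$ be a block of $G$ with defect group $D$, and let $e\ge\max(1,e(B))$.
 Let $N,Q\unlhd G$, with $Q$ a $p$-group. Suppose that $G/N=V\rtimes H$, where
 $V=QN/N$ is a faithful completely reducible module for the $p$-solvable group
 $H$, and that $DN/N$ is a Sylow $p$-subgroup of $G/N$. Then $\nu(H)=O(e^2)$.
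\end{prop}

\begin{proof}
Write $\bO_{p',p}(H)=K\rtimes P$ with $K=\bO_{p'}(H)$. The group $H/KP$ has a
faithful completely reducible module of order at most $|P|$, so
$|H:KP|\le|P|^{9/4}$ by the P\'alfy--Wolf bound for $p$-solvable groups
\cite{HM}. By Corollary~\ref{cor:chain} we may thus assume that $H=KP$.

We claim that $x^{p^e}=1$ for all $x\in P$. For this we may assume that
$P=\langle x\rangle$. Let $Y_0\le Y_1$ be the preimages of $VK$ and
$VK\langle x^{p^e}\rangle$. As $G=Y_iD$, the block $B$ covers a unique block
$b_i$ of $Y_i$. By Lemma~\ref{lem:cliff}(a), all characters of $b_0$ are
$Y_1$-invariant, so they extend to $Y_1$. In a block of $N$ covered by $b_1$,
choose a character $\theta$ with $Q\cap N$ in its kernel. Since
$NQ/(Q\cap N)=N/(Q\cap N)\times V$ and $Y_0/NQ$ is a $p'$-group,
$\chi(1)/\theta(1)$ is prime to $p$ for all $\chi\in\Irr(b_1|\theta)$. As
$D\cap Y_1$ maps onto a Sylow subgroup of $Y_1/N$, this means that
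$h(\chi)=h(\theta)$. By Lemma~\ref{lem:cliff}(b), $x^{p^e}$ centralises $V$,
and the claim follows.

By Lemma~\ref{lem:cliff}(a), applied to $Q$, the $H$-orbits on $\Irr(V)$ have
lengths with $p$-part at most $p^e$. Write $\Irr(V)$ as a direct sum of
subspaces that are permuted by $H$, each primitive for its stabiliser. Since
$\Psi(H)=0$, Lemma~\ref{lem:perm} gives a subnormal subgroup $H_*$ with
$\nu(H:H_*)=O(e)$ and $\Irr(V)=\bigoplus W_i$, where each $H_*$-module $W_i$ is
the sum of at most $m_0$ of these subspaces. Let $V=\bigoplus V_i$ be the dual
decomposition, and put $C_k=\bC_{H_*}(V_1\oplus\cdots\oplus V_k)$. Order the
summands so that $p$ divides $|C_{k-1}:C_k|$ for $k\le t$, and $C_t$ is a
$p'$-group. The normal subgroups $(\bigoplus_{i>k}V_i)\rtimes C_k$ of $VH_*$
have successive quotients $V_k\rtimes(C_{k-1}/C_k)$, with non-abelian Sylow
$p$-subgroups for $k\le t$. So $t\le e$ by Corollary~\ref{cor:chain}.

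It is therefore enough to show that $\nu(X)=O(e)$, where $X$ is the group
induced on one of the subspaces $U$ by a subnormal subgroup of $H$ that
stabilises it. Let $H_1\ge X$ be the primitive group on $U$, and $A$ a maximal
abelian normal subgroup of $H_1$. Then $A$ generates a field, so
$H_1/\bC_{H_1}(A)$ is cyclic. By the claim, $\nu(X:\bC_X(A))\le e$. By the
maximality of $A$, Lemma~\ref{lem:prim} applies to
$Y=\bO^{p'}(\bC_{H_1}(A))$. As the orbit lengths of $X\cap Y$ divide those of
$H$, we get $\nu(\bC_X(A))=\nu(X\cap Y)=O(e)$.
\end{proof}

Recall that a normal subgroup of $X$ is $p$-nilpotent if it is so modulo its
intersection with $\Phi(X)$ \cite[VI.6.3]{Hu}. Applying this to $\bO_{p,p'}(Y)$,
we see that
\begin{equation}   \label{eq:frat}
 \begin{gathered}
  \text{if $Y\unlhd X$ is $p$-solvable, $\bO_p(Y)\le\Phi(X)$ and
  $\bO_{p'}(Y)\le\bZ(Y)$,}\\
  \text{then $Y=\bO_p(Y)\times\bO_{p'}(Y)$.}
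 \end{gathered}
\end{equation}
Recall also that in the situation of Theorem~C, the set $\Irr(G|\la)$ is a
single block, of maximal defect (see \cite[Cor.~9.21]{Na}).

\begin{prop}   \label{prop:socle}
 In the situation of Theorem~{\rm C}, with $e\ge1$, let $R$ be the $p$-solvable
 radical of $G$, and let $T_1\times\cdots\times T_k$ be the socle of $G/R$.
 Then $\sum\nu(T_i)=O(e^2)$.
\end{prop}

\begin{proof}
By Corollary~\ref{cor:defect} we have $\Psi(G)\le4e$. Let $L_1,\ldots,L_k$ be
the pieces of the preimage of the socle, and let $X\ne1$ be a product of some
of them. Then $X$ is subnormal, and $\bF^*(X)=(Z\cap X)\times\bO_p(X)$. The
degrees in $\Irr(XZ|\la)$ have $p$-part at most $p^e$. So if $V$ is a chief
factor of $X$ inside $\bO_p(X)$, then Proposition~\ref{prop:irred} applies to
$X/\bC_X(V)$ acting on $\Irr(V)$.

We first show that $\nu(T_i)=O(e)$ for each $i$. Write $L=L_i$ and $T=T_i$. By
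Proposition~\ref{prop:irred}, we may assume that $L$ induces a trivial or
quasi-simple group on each of its chief factors inside $\bO_p(L)$. Their common
centraliser is $\bF^*(L)$. Hence $L/\bO_p(L)$ is quasi-simple, and $L$ induces
a quasi-simple group $H$ on $W=\Irr(V)$ for one such factor $V$. If $T$ is
alternating, we use $\Psi(G)\le4e$. If it is neither alternating nor of Lie
type in characteristic~$p$, we apply Lemma~\ref{lem:prim} to $H$. By
Lemma~\ref{lem:defchar}, applied to $L/\bO_p(L)$, we are left with
$T=\PSL_2(q)$, where $q=p^f$. Assume that $f>2e+4$.

If $H=\SL_2(q)$, then $L/\bO_p(L)=H$ and $Z\cap L=1$. The product of $\la$ and
the Steinberg character then gives $f\le e$. So $p$ is odd and $H=\PSL_2(q)$.
The stabiliser of a non-zero vector of $W$ is a proper subgroup whose order has
$p$-part larger than $\sqrt q$. By Dickson's list \cite[II.8.27]{Hu}, it
normalises a unique Sylow $p$-subgroup $P$. Let $W_P$ be the set of vectors
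with non-trivial stabiliser in $P$. These stabilisers have index at most $p^e$
in $P$, so any two meet non-trivially, and $W_P$ is a subspace. Every non-zero
vector lies in exactly one $W_P$. Now an involution $t\in H$ has
$\bC_W(t)\ne0$, so it normalises a Sylow $p$-subgroup. It then normalises
exactly two, and they are interchanged by $\bC_H(t)$. Thus $\bC_W(t)$ is the
union of two proper subspaces, which is absurd.

Next we claim that, for every $X$ as above, there is a non-central chief factor
$V$ inside $P=\bO_p(X)$ such that $X/X_1$ has non-abelian Sylow $p$-subgroups,
where $X_1$ is the product of the pieces of $X$ that centralise $V$. If some
maximal subgroup of $X$ does not contain $P$, let $V$ be the image of $P$
modulo its core. It is a self-centralising minimal normal subgroup of that
quotient. The perfect group $X_1$ lies in the core, and the claim follows.

Otherwise $P\le\Phi(X)$, and the $p$-solvable radical of $X$ is
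$P\times(Z\cap X)$ by \eqref{eq:frat}. As $X$ is perfect,
$[P,X,X]=[P,X]\ne1$. So there is a non-central chief factor $V=[P,X]/P_0$. We
work modulo $P_0$. The perfect group $X_1$ centralises $V$ and $P/V$, hence
$P$. If $L_i\le X$ does not centralise $V$, then $[L_i,X_1]$ is $p$-solvable,
so it is central in $X_1$. By the three subgroups lemma $[L_i,X_1]=1$. Hence
$V\cap X_1=1$, and the claim follows again.

By Proposition~\ref{prop:irred} and the first part, the pieces of $X$ outside
$X_1$ contribute $O(e)$ to $\sum\nu(T_i)$. Start with $X=L_1\cdots L_k$ and
repeat with $X_1$ in place of $X$. By Corollary~\ref{cor:chain}, this ends
after at most $e$ steps.
\end{proof}

Finally, we treat the case to which everything will be reduced.

\begin{prop}   \label{prop:layer}
 Let $E$ be a central product of normal quasi-simple subgroups $S_i$ of $G$.
 Suppose that $\bC_G(E)$ is a $p'$-group and $G/E$ is $p$-nilpotent. If $B$ is
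 a block of $G$ with defect group $D$ and $e\ge\max(1,e(B))$, then
 $a(D)=O(e^2)$.
\end{prop}

\begin{proof}
Each $S_i$ lies in or centralises any given normal subgroup, so $E$ fixes the
blocks of all normal subgroups. By the Fong--Reynolds theorem we may thus
assume that $B$ is \emph{quasi-primitive}: it covers a unique block of each
normal subgroup. For a set $K$ of indices, let $E_K=\prod_{i\in K}S_i$ and
$C_K=\bC_G(E_K)$. The group $D$ embeds in $\prod\Aut(S_i)$. So if $D\cap C_K$
is non-abelian, then so is $(D\cap C_K)/(D\cap C_{K\cup\{i\}})$ for some $i$.
By Corollary~\ref{cor:chain}, we can choose $K$ with $|K|\le e$ and $D\cap C_K$
abelian. It contains the set $I$ of those $i$ for which $D\cap S_i$ is
non-abelian.

Let $N/C_KE_K$ be the normal $p$-complement of $G/C_KE_K$, and let $b_N$ be the
block of $N$ covered by $B$. The $p$-group $P=G/N$ is a section of
$\prod_{i\in K}\Out(S_i)$, so its subgroups are generated by $O(e)$ elements.
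Also $G=DN$, and $B$ is the only block covering $b_N$. So
$\chi(1)/\theta(1)\le p^e$ for all $\theta\in\Irr(b_N)$ and
$\chi\in\Irr(G|\theta)$. Thus $|P:P_\theta|\le p^e$, and for some factor set
all irreducible projective representations of $P_\theta$ have degree at most
$p^e$. Every ordinary irreducible representation occurs in the tensor product
of one of these with the dual of another. So $e(P_\theta)\le2e$, and by
\eqref{eq:IP} there is an abelian $A\le P$ with $|P:A|\le p^{9e}$. By
\cite[Thm.~6.22]{Is}, each $\theta\in\Irr(b_N)$ extends to the preimage of a
subgroup of index at most $p^e$ in $A$. Hence all of them extend to $G_1$,
where $G_1/N=A^{p^e}$. The block $B_1$ of $G_1$ covering $b_N$ has defect group
$D_1=D\cap G_1$, and $\nu(D:D_1)=O(e^2)$.

Let $\eta$ be a character in the block of $E_I$ covered by $B$. The block of
$C_KE_{K\setminus I}$ covered by $B$ has abelian defect groups, so its
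characters have height zero. Heights do not change on passing from the central
product $C_KE_K$ to $N$, nor on extending to $G_1$. So $h(\chi)=h(\eta)$ for
all $\chi\in\Irr(B_1|\eta)$, and $D_1E_I/E_I$ is abelian by
Lemma~\ref{lem:cliff}(b). For $i\in I$, Theorem~\ref{thm:simple} applies to
$S_i\le N\unlhd G_1$ and gives $a(D_1/\bC_{D_1}(S_i))=O(e)$. Since $D_1$ embeds
in
$$D_1E_I/E_I\times\prod_{i\in I}D_1/\bC_{D_1}(S_i)$$
and $|I|\le e$, we conclude that $a(D_1)=O(e^2)$.
\end{proof}

\section{Proof of Theorem A}   \label{sec:A}

We call a block $B$ of $G$ \emph{reduced} if it is quasi-primitive,
$\bO_{p'}(G)$ is central, and the blocks of the components of $G$ that lie
under $B$ are not nilpotent. In this situation we write $Z=\bO_{p'}(G)$ and
$Q=\bO_p(G)$, and $E=S_1\cdots S_t$ for the product of the components. Thus
$\bF^*(G)=ZQE$.

We shall use the following fact \cite[9.17--9.20]{Na}. If $B$ has defect group
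$D$ and covers a $G$-invariant block $b$ of $M\unlhd G$, and if
$\bC_G(D\cap M)\le M$, then $B$ is the only block covering $b$, and $DM/M$ is a
Sylow $p$-subgroup of $G/M$.

\begin{thm}   \label{thm:struct}
 Let $B$ be a reduced block of $G$, and let $e\ge\max(1,e(B))$. Then there is
 $\bF^*(G)\le G_0\unlhd G$ with $\nu(G:G_0)=O(e^2)$, such that $G_0$ normalises
 every $S_i$, the group $G_0/E$ is $p$-nilpotent, and $G_0/\bC_{G_0}(Q)$ is a
 $p$-group.
\end{thm}

\begin{proof}
Let $D$ be a defect group of $B$, and for $N\unlhd G$ let $b_N$ be the block of
$N$ covered by $B$. Let $b_i$ be the block of $S_i$ covered by $b_E$. Its
defect group $D\cap S_i$ is not central. Let $G_1$ be the kernel of the action
of $G$ on $\Omega=\{S_1,\ldots,S_t\}$, and put $M=\bF^*(G)\bC_{G_1}(Q)$. As in
\cite[Lemma~4.2]{MN}, we have $\bC_G(D\cap M)\le M$, and $M/\bF^*(G)$ is
solvable, being a section of $\prod\Out(S_i)$.
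\medskip

\emph{Step 1. We have $\Psi(G/M)\le4e$.}
Let $\Gamma_i$ be the set of characters in $\Irr(b_i)$ that are trivial on
$\bZ(S_i)_p$. The transversals of the $\Gamma_i$ correspond to the characters
of $b_{\bF^*(G)}$ that are trivial on $Q$. By Theorem~\ref{thm:affine}(b), for
$N=\bF^*(G)$ there is $\theta\in\Irr(b_N)$ with
$$\delta(G_\theta M/M)\le\delta(G/M).$$
Suppose that such a $\theta$ exists for some $N\unlhd G$ with
$\bF^*(G)\le N<M$, and let $L/N\le M/N$ be a chief factor of $G$. It is
abelian, and the stabiliser of $b_L$ in $\Irr(L/N)$ is transitive on
$\Irr(b_L|\theta)$. So $G_\theta$ acts affinely on this set. For $\eta$ in it we
have $G_\eta=(G_\theta)_\eta L$. Hence Theorem~\ref{thm:affine}(a) gives a
character of $b_L$ with the same property. Eventually we reach $N=M$. Then
$\Irr(G|\theta)\subseteq\Irr(B)$, and Corollary~\ref{cor:defect} gives
$\chi\in\Irr(B)$ with
$$d(\chi)\le\nu(D\cap M)+\delta(G/M)=\nu(D)-\Psi(G/M)/4.$$

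\emph{Step 2. We have $\nu(G:G_1)=O(e)$.}
Let $X=G/G_1$. As $M\le G_1$, the group $D$ maps onto a Sylow subgroup of $X$,
and $\Psi(X)\le4e$. The set $\Gamma_i$ is a non-nilpotent block of
$S_i/\bZ(S_i)_p$, so it contains two different degrees \cite{OT}. Given
$\Delta\subseteq\Omega$, choose $\theta_i\in\Gamma_i$ to be of smallest degree
exactly when $S_i\in\Delta$. The stabiliser of
$\theta_1\cdots\theta_t\in\Irr(b_E)$ fixes $\Delta$, so $\nu(X:X_\Delta)\le e$
by Lemma~\ref{lem:cliff}(a). Let $X_*=Y_0/G_1$ be given by
Lemma~\ref{lem:perm}. We have to show that $\nu(X_*)=O(e)$.

If $D\cap Y_k$ acts non-trivially on some $X_*$-orbit, let $E_k$ be the product
of the components in this orbit, and put $Y_{k+1}=\bC_{Y_k}(E_k)$. Note that
$E_k\le Y_k$. If $x\in D\cap Y_k$ moves $S_i\le E_k$ and $u\in D\cap S_i$ is
not central, then $[u,x]\notin Y_{k+1}$. So by Corollary~\ref{cor:chain} the
process ends after at most $e$ steps. The image of $D\cap Y_k$ in $X$, modulo
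that of $D\cap Y_{k+1}$, is a section of $Y_k/Y_{k+1}E_k$, which embeds in
$\Out(S_i/\bZ(S_i))\wr\fS_{m_0}$. So it has a subnormal series with $O(1)$
cyclic factors. Its exponent divides $m_0!$, so its order is bounded. This
proves Step~2.
\medskip

\emph{Step 3. There is $\bF^*(G)\le G_2\unlhd G$ with $G_2\le G_1$ and
$\nu(G:G_2)=O(e^2)$, such that $C_2=\bC_{G_2}(E)$ is $p$-solvable, $G_2/EC_2$
is $p$-nilpotent, and $G_2$ induces a $p$-group on $\bZ(E)_p$.}
Call $S_i$ \emph{exceptional} if $p=2$ and $S_i/\bZ(S_i)$ is $\PSL_3(4)$,
$\PSU_6(2)$, $^2E_6(2)$ or $D_4(q)$. If $S_i$ is not exceptional, then the
$p$-chief factors of $\Out(S_i)$ are cyclic, and $\bO^{p'}(\Out(S_i))$ induces
a $p$-group on $\bZ(S_i)_p$ (see \cite[Thm.~2.5.12 and \S6.1]{GLS}). In
particular $\bO^{p'}(\Out(S_i))$ is $p$-nilpotent. If $S_i$ is exceptional, let
$A_i\unlhd\Out(S_i)$ consist of the products of diagonal and field
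automorphisms in the case $D_4(q)$, and let $A_i=1$ in the other cases. Then
$A_i$ is abelian, has index at most~$12$, and centralises $\bZ(S_i)$.

We claim that $D\cap S_i$ is non-abelian if $S_i$ is exceptional. In
characteristic~$2$ it is a Sylow subgroup. For $D_4(q)$ with $q$ odd, it is the
image of a Sylow $2$-subgroup of $\bH^F$, with $\bH$ as in
Section~\ref{ssec:class}(ii). Here $\bH$ is not a torus, since $b_i$ has two
different degrees. No element of the Weyl group permutes cyclically the factors
of a Levi subgroup of type $A_1^3$. So either $\bH^F$ has a simple section with
non-abelian Sylow $2$-subgroups, or $\bH$ has an $F$-stable factor of type
$A_1$. In the latter case the map $\bH\to\PGL_2$ has connected kernel, because
roots of $D_4$ are indivisible in the weight lattice, and so $\bH^F$ maps onto
$\PGL_2(q)$. The claim follows. By Corollary~\ref{cor:chain}, there are at most
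$e$ exceptional components.

Now let $C=\bC_G(E)$, with $p$-solvable radical $R$. Then $\bF^*(C)=Z\times Q$
and $e(b_C)\le e$, so Proposition~\ref{prop:socle} applies to the socle
$T_1\times\cdots\times T_k$ of $C/R$. By the order formulae and
\eqref{eq:lte}, a simple group $T$ of order divisible by $p$ has
$\nu(\Aut(T))=O(\nu(T))$. So the index in $G$ of the centraliser of this socle
has valuation $O(e^2)$, and that centraliser meets $C$ in $R$. Let $Y$ be the
group of elements of $G_1$ that centralise the socle and map into $A_i$ for all
exceptional $S_i$. Then $G_2=Z\bO^{p'}(Y)$ is as required.
\medskip

\emph{Step 4. Conclusion.}
We use bars for images modulo $E$. Let $W=\bar Q\cap\Phi(\bar G_2)$ and
$V=\bar Q/W$. By a theorem of Gasch\"utz \cite[III.4]{Hu}, $V$ is a completely
reducible module and has a complement $H_0$ in $\bar G_2/W$. Let $N\unlhd G_2$
be the preimage of $\bC_{H_0}(V)$, and put
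$$G_0=NQ=\bC_{G_2}(V)\unlhd G.$$
Then $G_2/N=V\rtimes H$ with $H\cong G_2/G_0$ faithful and $p$-solvable. Since
$Q\bC_{G_2}(Q)\le G_0$, the group $D\cap G_2$ maps onto a Sylow subgroup of
$G_2/G_0$, and hence of $G_2/N$. By Proposition~\ref{prop:psolv},
$\nu(G_2:G_0)=O(e^2)$.

The group $\bar C_2$ is a central quotient of $C_2$, so
$\bO_p(\bar C_2)=\bar Q$ and $\bO_{p'}(\bar C_2)=\bar Z$. By \eqref{eq:frat},
$(\bar N\cap\bar C_2)/W$ is a $p'$-group. As $\bar G_2/\bar C_2$ is
$p$-nilpotent, so is $\bar N/W$. Hence $\bar N$ and $\bar G_0=\bar N\bar Q$ are
$p$-nilpotent. In particular, $G_0$ induces a $p$-group on
$\bar Q\cong Q/\bZ(E)_p$. It does so on $\bZ(E)_p$ by Step~3, and therefore
on~$Q$.
\end{proof}

We can now prove the results of the introduction.

\begin{proof}[Proof of Theorem A]
By the height zero theorem we may assume that $e=e(B)\ge1$. Among all blocks
with defect groups isomorphic to $D$ and largest height $e$, choose $B$ and $G$
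with $|G:Z|$ minimal, where $Z=\bO_{p'}(\bZ(G))$. By the Fong--Reynolds
theorem, $B$ is quasi-primitive. Suppose that $Z\le N\unlhd G$ and that $B$
covers a nilpotent block of $N$. The K\"ulshammer--Puig theorem, in the form
\cite[Thm.~2.6]{MNST}, gives a block with the same defect groups and heights in
a central $p'$-extension of a group of order $|G:N|\,|D\cap N|$. By minimality,
$N=Z\times(D\cap N)$. Applying this to $\bO_{p'}(G)$, and to the product of $Z$
with the conjugates of a component, we see that $B$ is reduced.

Let $G_0$ be as in Theorem~\ref{thm:struct}, and let $b$ be the block of $G_0$
covered by $B$. It has defect group $P=D\cap G_0$, and $e(b)\le e$. The
$p'$-elements of $\bC_{G_0}(E)$ centralise $\bF^*(G)$, so
$\bC_{G_0}(E)=Z\times Q$. Hence $G_0/Q$ and $EQ/Q$ satisfy the hypotheses of
Proposition~\ref{prop:layer}. By \cite[Thm.~9.9]{Na}, $b$ dominates a block of
$G_0/Q$ with defect group $P/Q$, whose heights are then at most $e$. So
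$a(P/Q)=O(e^2)$.

The block of $\bC_{G_0}(Q)$ covered by $b$ is invariant, and
$G_0/\bC_{G_0}(Q)$ is a $p$-group, so $G_0=P\bC_{G_0}(Q)$. By
Lemma~\ref{lem:Q} and \eqref{eq:IP} we get $a(P)=O(e^2)$. Therefore
$$e(D)\le a(D)\le a(P)+\nu(G:G_0)=O(e^2).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem B]
By Theorem~A and the Chermak--Delgado theorem, $D$ has an abelian normal
subgroup of index $p^n$, where $1\le n=O(e(B)^2)$. A group of order $p^n$ has
class at most $n$, and so derived length at most $\log_2n+1$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Let $B$ be the block with $\Irr(B)=\Irr(G|\la)$, so that $e(B)\le e$. If $e=0$,
then the Sylow $p$-subgroups of $G$ are abelian, so they centralise $\bF^*(G)$
and lie in it. Let $e\ge1$. For $N\unlhd G$ we have
$\bF^*(N)=(Z\cap N)\times\bO_p(N)$, so only one block of $N$ lies over
$\la_{Z\cap N}$. Thus $B$ is reduced, with $E=1$. The group $G_0$ of
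Theorem~\ref{thm:struct} is then $p$-nilpotent, and its normal $p$-complement
is $\bO_{p'}(G)=Z$. Hence $G_0=Z\times\bO_p(G)$, and the result follows.
\end{proof}

\end{document}
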